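\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\C}{{\mathbb C}} \nc{\Z}{{\mathbb Z}}
\nc{\V}{{\mathbb V}} \nc{\UU}{{\mathbb U}}
\nc{\g}{{\mathfrak g}} \nc{\z}{{\mathfrak z}}
\nc{\fa}{{\mathfrak a}} \nc{\fo}{{\mathfrak o}} \nc{\fw}{{\mathfrak w}}
\nc{\ghat}{\widehat{\g}} \nc{\cG}{\check G} \nc{\Gad}{G_{\on{ad}}}
\nc{\B}{{\mathcal B}} \nc{\D}{{\mathcal D}} \nc{\F}{{\mathcal F}}
\nc{\K}{{\mathcal K}} \nc{\OO}{{\mathcal O}} \nc{\M}{{\mathcal M}}
\nc{\N}{{\mathcal N}} \nc{\PP}{{\mathcal P}} \nc{\LL}{{\mathcal L}}
\nc{\E}{{\mathcal E}} \nc{\fD}{{\mathfrak D}}
\nc{\Bun}{\on{Bun}} \nc{\Rep}{\on{Rep}} \nc{\Hom}{\on{Hom}}
\nc{\Av}{\on{Av}} \nc{\ad}{\on{ad}} \nc{\Ind}{\on{Ind}}
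\nc{\CT}{\on{CT}} \nc{\crit}{{\on{crit}}}
\nc{\gmod}{\ghat_\crit\text{-}\mathrm{mod}}
\nc{\ppart}{(\!(t)\!)}

\begin{document}

\title[A local-global principle for Hecke eigensheaves]
{A local-global principle for Hecke eigensheaves with wild ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be a simply-connected simple group of type $A$, $D$ or $E$, and let $\sigma$ be an irreducible meromorphic $\cG$-connection on a complex curve, with arbitrary irregular singularities. We determine the level structures for which $\sigma$ has a non-zero Hecke eigensheaf. Such a sheaf exists if and only if, at each point of the curve, there is a non-zero Kac--Moody module of critical level which has the prescribed equivariance and whose central character is an oper on the formal type of $\sigma$. This is the criterion predicted by the local-global conjecture of Frenkel and Gaitsgory. The local modules are found in the cohomology of the eigensheaf, twisted by a power of the theta bundle. For the converse we prove that localization annihilates no non-zero finitely generated module whose central character is an irreducible global oper.
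\end{abstract}

\maketitle

\section{Introduction}

An automorphic representation is a tensor product of local factors, and these are governed by the restrictions of its Galois parameter to the local Galois groups. The existence of an eigenform with given parameter and given level is therefore, in essence, a local question. This paper is about the geometric version of that principle.

Let $X$ be a complex projective curve and $\sigma$ a $\cG$-connection with poles on a finite set $S$. Choose at each $s\in S$ a compact open subgroup $K_s$ of the loop group and a character $\psi_s$. E.~Frenkel and D.~Gaitsgory \cite{FG} proposed that the category of $(K,\psi)$-equivariant Hecke eigensheaves with eigenvalue $\sigma$ has the description
\begin{equation}\label{conj}
\on{Aut}_\sigma^{(K,\psi)}\;\simeq\;\bigotimes_{s\in S}\gmod_{\chi_s}^{(K_s,\psi_s)}.
\end{equation}
Here $\chi_s$ is an oper structure on the restriction of $\sigma$ to the punctured disc at $s$, and the factors are the categories of equivariant modules of critical level with central character $\chi_s$. Frenkel and B.~Gross \cite[\S16]{FGr} put forward their rigid connection on ${\mathbb P}^1$ as a first test of \eqref{conj} with wild ramification.

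That example is now well understood, by the work of Heinloth, Ng\^o and Yun \cite{HNY}, Zhu \cite{Zhu} and Yi \cite{Yi}. The arguments use an explicit moduli stack on which the eigensheaf is forced by its equivariance. Zhu also wrote down a candidate eigensheaf for any level subgroup on any curve, and left its non-vanishing as a conjecture. Without ramification, the geometric Langlands conjecture is now a theorem (see \cite{GR,GLC2} and their sequels). For regular singularities, F{\ae}rgeman \cite{Fa} has given a construction of eigensheaves with tame level structure. We know of no earlier result which treats all irregular singularities and all level structures.

In this paper we prove, for simply-laced $G$ and irreducible $\sigma$, that \emph{one side of \eqref{conj} is non-zero if and only if the other one is}. The curve, the singularities and the pairs $(K_s,\psi_s)$ are arbitrary. The proof gives constructions in both directions. The cohomology of a non-zero eigensheaf, suitably twisted, is non-zero and produces objects of the local categories. Conversely, a non-zero finitely generated module whose central character comes from an irreducible global oper has non-zero localization.

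We do not prove the equivalence \eqref{conj} itself, and we say nothing about groups which are not simply-laced. Our eigensheaves are bounded complexes of $\D$-modules, with no claim of coherence or perversity. As in the classical theory, the Hecke property is required at almost all points. When $\sigma$ is an oper which is regular outside $S$, the setting of \cite{FGr}, we obtain it on the whole of $X-S$.

\medskip

The main idea is to move one step away from the critical level $-h$, where $h$ is the Coxeter number. At the levels $-h\pm1$ the spherical modules with trivial action of the center of $G$ form a semi-simple category, which the Hecke functors identify with $\Rep(\cG)$. As a result, the Hecke property controls the cohomology of an eigensheaf tensored with any tautological adjoint bundle. It also makes this cohomology a module over a chiral algebra $A^\pm_\sigma$. The algebra $A^+_\sigma$ is the product of a critical level vacuum algebra and the basic representation. The product of $A^+$ and $A^-$ receives a map from the differential operators on the loop group. So a pair of modules gives a $\D$-module on the loop group, and this lets us carry a level structure from one module to another.

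Several ingredients are not new. The algebra $A^-_\sigma$ is the chiral Hecke algebra of Beilinson and Drinfeld. Extensions of affine vertex algebras by Weyl modules at such levels are studied in \cite{CG,FGo}, and our description of $A^+_\sigma$ is a critical level form of the coset construction of \cite{ACL}. The cuspidality of eigensheaves goes back, in the unramified case, to \cite{BG}. Detecting a localized module by its Whittaker coefficient is the method of \cite{GLC2,Fa}.

\medskip

The paper is arranged as follows. Section \ref{notation} fixes the notation, Section \ref{results} states the theorems, and Section \ref{special} gives some special cases. The local algebra is developed in Sections \ref{levels} and \ref{chiral}. In Sections \ref{cusp} and \ref{coh} we pass from eigensheaves to modules, and in Sections \ref{transfer} and \ref{loc} from modules to eigensheaves.

\section{Eigensheaves and Kac--Moody modules}\label{notation}

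Let $G$ be a simply-connected, simply-laced simple group over $\C$, with Lie algebra $\g$, Borel subgroup $B=TN$, degrees $d_i$ and Coxeter number $h$. We normalize the invariant form so that roots have square length $2$. The dual group $\cG$ is isomorphic to the adjoint group $\Gad$.

Let $X$ be a smooth connected projective curve, with completed local rings $\OO_x$ and local fields $F_x$. For a finite non-empty set $S\subset X$ put
$$
U=X-S,\qquad \OO_S=\prod_{s\in S}\OO_s,\qquad \K=\prod_{s\in S}F_s.
$$
Let $\ghat$ be the Kac--Moody extension of $\g(\K)$, and $K(m)\subset G(\OO_S)$ the $m$th congruence subgroup. All $\ghat$-modules are smooth. We write $gM$ for the twist of $M$ by $g\in\Gad(\K)$. A complex of modules is \emph{small} if it is bounded and its terms have at most countable dimension and are $K(m)$-integrable for some $m$. A finitely generated module is small.

By the Feigin--Frenkel theorem \cite{Fr}, the central characters at the critical level are the $\cG$-opers on the punctured discs. A \emph{$\chi$-module} is a module of critical level with central character $\chi$. If $\chi$ is an oper on $U$, we apply this term to its restriction to the punctured discs at $S$. Every connection on a punctured disc has an oper structure \cite{FZ}. A connection on $U$ is \emph{irreducible} if it has no horizontal reduction to a proper parabolic subgroup. It then has an oper structure on a dense open subset \cite{Ar}.

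A \emph{level structure} at $x$ is a pair $(K_x,\psi_x)$. Here $K_x$ is a connected closed subgroup of a parahoric subgroup of $G(F_x)$ which contains a congruence subgroup, and $\psi_x$ is a continuous character of its Lie algebra. It is \emph{unramified} if it equals $(G(\OO_x),0)$. We fix a splitting over $K_x$ of the basic central extension of $G(F_x)$, and write $(K,\psi)$ for the product over $S$. A module of integral level is \emph{$(K,\psi)$-equivariant} if the action of $\on{Lie}K$, with $\psi$ subtracted, integrates to $K$.

\medskip

Let $\B$ be the scheme of $G$-bundles on $X$ trivialized on the formal discs at $S$. A \emph{sheaf} on $\B$ is a bounded complex of $\D$-modules on $\B/K(m)$ for some $m$. A $(K,\psi)$-equivariant sheaf is a bounded complex of $\psi$-twisted $\D$-modules on $\B/K$. For a finite set $I$ and $V\in\Rep(\cG^I)$ we have a Hecke functor $H_V$. A sheaf $\F$ is an \emph{eigensheaf over $U$} with eigenvalue $\sigma$ if it is given isomorphisms
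$$
H_V(\F)\simeq\F\boxtimes\sigma_V\qquad\text{on }\B\times U^I,
$$
functorial in $V$ and compatible with permutations, with restriction to diagonals and with composition.

Let $\Theta$ be the positive generator of $\on{Pic}(\Bun_G)$. The quasi-coherent cohomology groups $H^q(\B,\F\otimes\Theta^k)$ are $\ghat$-modules of level $k$, equivariant if $\F$ is. In the other direction, a complex $C$ of modules of critical level has a derived localization $\Delta(C)$, which we untwist by $\Theta^h$. Its derived fiber at $\PP$ is, up to a line, the Lie algebra homology
$$
H_\bullet(\Gamma(U,\ad\PP),C).
$$
If $C$ is bounded, then $\Delta(C)$ is bounded above.

We also need the averaging functor $\Av^{K,\psi}$. Let $H\subset K$ be a normal open pro-unipotent subgroup on which $\psi$ vanishes. On sheaves, $\Av^{K,\psi}$ is the twisted direct image along $\B/H\to\B/K$. On $H$-integrable modules it is given by the relative Chevalley complex
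\begin{equation}\label{av}
\Av^{K,\psi}(C)=C^\bullet\bigl(\on{Lie}K,H;\,\OO(K)\otimes C\otimes\C_{-\psi}\bigr),
\end{equation}
where $a\in\ghat$ acts on a function $\varphi:K\to C$ by $(a\varphi)(k)=(\on{Ad}_ka)\varphi(k)$. It takes small complexes to small complexes and $\chi$-modules to complexes of $\chi$-modules, and its cohomology is $(K,\psi)$-equivariant. If $L'$ is $K$-integrable, then
\begin{equation}\label{proj}
\Av^{K,\psi}(C\otimes L')\simeq\Av^{K,\psi}(C)\otimes L'.
\end{equation}

We use the standard formalism of convolution (\cite[\S7]{BD1}, \cite[\S\S20--22]{FG}, and \cite{GLC2} for moving points). Global sections, localization and the Hecke functors over $U$ commute with translation by $G(\K)$ and with averaging. When trivializations are added at points of $U$, global sections and localization intertwine the Hecke functors at these points with convolution of modules.

\section{The local-global principle}\label{results}

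\begin{thm}\label{main}
Let $\sigma$ be an irreducible meromorphic $\cG$-connection on $X$. For each $x\in X$ let $(K_x,\psi_x)$ be a level structure, unramified for almost all $x$, and let $\chi_x$ be any oper structure on the restriction $\sigma_x$ of $\sigma$ to the punctured disc. The following are equivalent.

{\em (a)} For some finite set $S$, outside of which $\sigma$ is regular and the level structures are unramified, there is a non-zero $(K,\psi)$-equivariant eigensheaf over $X-S$ with eigenvalue $\sigma$.

{\em (b)} For every $x$, the category $\gmod_{\chi_x}^{(K_x,\psi_x)}$ is non-zero.

If these hold, one may take in {\em (a)} any non-empty $S$ outside of which $\sigma$ has a regular oper structure and the level structures are unramified.
\end{thm}

The two implications come from the next two results. We denote by $L_c$ the irreducible integrable $\ghat$-modules of level one.

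\begin{thm}\label{theta}
Let $\F$ be a non-zero eigensheaf over $U$ with irreducible eigenvalue $\sigma$, and let $\chi=(\chi_s)_{s\in S}$ be oper structures on the $\sigma_s$. Then the groups $H^q(\B,\F\otimes\Theta^{1-h})$ are not all zero, and there are isomorphisms of $\ghat$-modules
$$
H^q(\B,\F\otimes\Theta^{1-h})\simeq\bigoplus_cM^q_c\otimes L_c,
$$
where the $M_c^q$ are $\chi$-modules. They are $(K,\psi)$-equivariant if $\F$ is.
\end{thm}

\begin{thm}\label{nonvan}
Let $\chi$ be an oper on $U$ whose underlying connection is irreducible, and let $C$ be a small complex of $\chi$-modules. If $C$ is not acyclic, then $\Delta(C)\neq0$.
\end{thm}

\section{Special cases}\label{special}

For the most familiar level structures, condition (b) can be read off from known results. The following cases may be combined freely at different points.

\medskip

{\bf Case I.} $K_x$ is the $m$th congruence subgroup, $m\geq1$, and $\psi_x=0$. The center acts on the module induced from the trivial character through the functions on opers with singularity of order at most $m$, and the module is free over this ring \cite{EF,FG}. These are the opers of slope at most $m-1$ \cite{CK}. So the condition is that $\sigma_x$ have slope at most $m-1$.

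\medskip

{\bf Case II.} $K_x$ is an Iwahori subgroup and $\psi_x=0$. A non-zero equivariant module receives a non-zero map from a Verma module of integral highest weight. By the description of the action of the center on Verma modules \cite{FG,Fr}, the condition is that $\sigma_x$ have a regular singularity with unipotent monodromy.

\medskip

{\bf Case III.} $K_x$ is the radical of an Iwahori subgroup and $\psi_x$ is an affine generic character. By \cite[Lemma 5]{FF} and \cite[\S16]{FGr}, the condition is that $\sigma_x$ have an oper form with the same leading terms as the Frenkel--Gross connection attached to $\psi_x$ has at infinity.

\medskip

Whatever the level structure, condition (b) involves only the formal types. This gives the following link between automorphic rigidity, in the spirit of Yun \cite{Yun}, and the rigidity of connections. For tame data compare \cite{Fa}.

\begin{cor}
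Suppose that $\sigma$ is the only irreducible connection satisfying {\em (a)} for the given level structures. Then every irreducible connection which is formally isomorphic to $\sigma$ at all points of $X$ is isomorphic to $\sigma$.
\end{cor}

\section{The levels $-h\pm1$}\label{levels}

We first work at a single point. Put $k_\pm=-h\pm1$. For a dominant weight $\lambda$ \emph{in the root lattice}, let $E_\lambda$ be the irreducible representation of $G$ and $\V^\pm_\lambda$ the Weyl module of level $k_\pm$ induced from it. Let $L$ be the basic representation, of level one.

At any integral level, $V\in\Rep(\cG)$ acts by convolution $V\star$ on the $G[[t]]$-equivariant derived category of modules. The action is monoidal, so $V^*\star$ is adjoint to $V\star$. We write $\Hom^\bullet$ for the complex of morphisms in this category, and set
$$
T^\pm(V)=V\star\V_0^\pm.
$$
We will use two known results. Both hold in families over $U^I$, compatibly with restriction to diagonals and with factorization.

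The first is the theorem of Beilinson and Drinfeld \cite[\S5]{BD1} (see also \cite{Ra1,GLC2}). Let $\V_\crit$ be the vacuum module of critical level. It is flat over its center $\z$, the ring of functions on opers on the disc. If ${\mathcal V}$ is the vector bundle attached to $V$ and the universal oper, then
\begin{equation}\label{BD}
V\star\V_\crit\simeq\V_\crit\otimes_\z{\mathcal V},
\end{equation}
compatibly with tensor products. Since $L$ is a representation of the central extension of the loop group, tensoring with $L$ commutes with convolution. So \eqref{BD} holds also for the module $\V_\crit\otimes L$ of level $k_+$.

The second concerns the chiral algebra $\fD$ of differential operators on $\Gad$ at the levels $(k_+,k_-)$ (\cite{AG}, \cite[\S21]{FG}). It is the space of sections of the delta module of $\Gad[[t]]$ in $\Gad\ppart$, and it has commuting actions at these two levels, whose sum is $-2h$. One has
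\begin{equation}\label{cdo}
\Hom^\bullet(\V_\lambda^\pm,\fD)=\V^\mp_{\lambda^*},\qquad
\Hom^\bullet(T^\pm(V),\fD)=T^\mp(V^{*\tau}).
\end{equation}
Here $\tau$ is the Chevalley involution of $\cG$. The second formula follows from the first by adjunction, because left convolution of the delta module with $V$ is its right convolution with $V^\tau$.

\begin{prop}\label{KL}
The modules $\V_\lambda^\pm$ are irreducible, and injective over $G[[t]]$. Every $\Gad[[t]]$-integrable module of level $k_\pm$ is a direct sum of them. The functor $T^\pm$ takes the irreducible representations of $\cG$ bijectively to the modules $\V_\lambda^\pm$.
\end{prop}

\begin{proof}
We start with $k_+$. By the criterion of Gorelik and Kac \cite{GK}, the vacuum module of level $k$ is irreducible when $k+h$ is the reciprocal of a positive integer. So $\V_0^+$ is isomorphic to its contragredient. The vacuum vector of $\V_\crit\otimes L$ and the functional dual to it then exhibit $\V_0^+$ as a direct summand of $\V_\crit\otimes L$. By \eqref{BD}, $T^+(V)$ is a direct summand of a sum of copies of $\V_\crit\otimes L$. Hence it is a module, projective over the enveloping algebra of $t^{-1}\g[t^{-1}]$. It is graded by the generalized eigenvalues of the Sugawara operator $L_0$, which are non-negative, so it is free over this algebra.

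Its character can be computed in the category $\OO$. There $V\star$ is convolution with the central sheaf of \cite{Ga}, whose class in the group ring of the affine Weyl group is $\sum_\mu\dim V(\mu)\,t^\mu$. This ring acts on the classes of Verma modules $M(\nu)$ through the dot action, in which $t^\mu$ is translation by $\pm(k+h)\mu=\pm\mu$. Therefore
$$
\on{ch}T^+(V)=\sum_{w\in W}\sum_\mu(-1)^{\ell(w)}\dim V(\mu)\,\on{ch}M(w\rho-\rho\pm\mu).
$$
If $V$ is irreducible, the weights $\pm\mu$ are those of a representation $E_\lambda$, and $V\mapsto\lambda$ is a bijection. By Weyl's formula the sum is $\on{ch}\V_\lambda^+$. A free module with this character is generated by its lowest component, so $T^+(V)\simeq\V_\lambda^+$.

For $\lambda\neq0$ the eigenvalues of $L_0$ on $\V^+_\lambda$ are positive, so $\Hom(\V_0^+,\V_\lambda^+)=0$. By adjunction
$$
\Hom(T^+(V),T^+(V'))=\Hom(\V_0^+,T^+(V^*\otimes V'))=\Hom_{\cG}(V,V').
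$$
Every non-zero submodule of $\V^+_\lambda$ receives a non-zero map from a Weyl module, so $\V_\lambda^+$ is irreducible. It is then isomorphic to a contragredient Weyl module. As a $G[[t]]$-module the latter is coinduced from $G$, hence injective. Thus there are no higher extensions between Weyl modules. Any $\Gad[[t]]$-integrable module has an increasing filtration by quotients of Weyl modules, and so is their direct sum.

We turn to $k_-$. By the above and \eqref{cdo},
$$
\fD=\bigoplus_\lambda\V_\lambda^+\otimes\V^-_{\lambda^*}.
$$
Applying $\Hom(\V_\mu^-,\cdot)$ and using \eqref{cdo} again, we find that $\dim\Hom(\V^-_\mu,\V^-_\lambda)=\delta_{\lambda\mu}$. The first two assertions follow as before. The third follows by comparing the two formulas in \eqref{cdo}.
\end{proof}

\section{Chiral algebras attached to a connection}\label{chiral}

We now let the points move in $U$, and use the language of \cite{BD2}. For $V\in\Rep(\cG^I)$ we have an object $T_I^\pm(V)$ over $U^I$, and $\Hom^\bullet$ now takes values in complexes of $\D$-modules on $U^I$. A complex $\M$ of $\D$-modules on $U^2$ has \emph{residue maps}
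$$
j_*j^*H^q(\M)\longrightarrow i_*H^q(i^*\M),
$$
where $i$ is the diagonal, $j$ is its complement, and $i^*$ is the derived pull-back of $\OO$-modules. For $T_2^\pm(V\boxtimes V')$ we obtain
$$
m^\pm_{V,V'}:\;j_*j^*\bigl(T^\pm(V)\boxtimes T^\pm(V')\bigr)\longrightarrow i_*T^\pm(V\otimes V').
$$

Let $\sigma$ be a $\cG$-connection on $U$. The functions on $\sigma$ form a commutative algebra in the category of $\cG$-representations with connection. Convolving the vacuum with this algebra gives a chiral algebra
$$
A^\pm_\sigma=\bigoplus_VT^\pm(V)\otimes\sigma_V^*,
$$
where $V$ runs over the irreducible representations. Its bracket is given by the maps $m^\pm_{V,V'}$. The summand $\V_0^\pm$ supplies the Kac--Moody currents, and the jets of $\Gad$ act on $A_\sigma^\pm$ by automorphisms.

By an \emph{$A^\pm_\sigma$-module} we mean a chiral module supported at $S$. This notion depends only on the restrictions $\sigma_s$. Such a module is in particular a $\ghat$-module. The action of the jets shows that its twists by $\Gad(\K)$ are $A_\sigma^\pm$-modules, and that \eqref{av} is a complex of $A_\sigma^\pm$-modules.

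The following observation will be used three times. Let $\M_2$ be a bounded below equivariant complex of level $k_\pm$ over $U^2$, and $\M_1$ its restriction to the diagonal. Consider the evaluation maps
\begin{equation}\label{ev}
T_I^\pm(V)\otimes\Hom^\bullet(T_I^\pm(V),\M_I)\longrightarrow\M_I.
\end{equation}
By Proposition \ref{KL}, they identify the part of $H^q(\M_1)$ fixed by the center of $G$ with
$$
\bigoplus_VT^\pm(V)\otimes H^q\Hom^\bullet(T^\pm(V),\M_1).
$$
The same holds for $\M_2$ away from the diagonal, with pairs $V,V'$. Since the maps \eqref{ev} are defined on all of $U^2$, they commute with residues. So on these parts the residue of $\M_2$ is determined by $m^\pm_{V,V'}$ and the complexes $\Hom^\bullet(T_2^\pm(V\boxtimes V'),\M_2)$.

For an oper $\chi$ on $U$ or on the punctured discs, let $\V_\chi$ be the quotient of the chiral algebra $\V_\crit$ by the corresponding ideal of $\z$. Its modules at $S$ are the $\chi$-modules. Let $\sigma'$ be the connection with $\sigma'_V=\sigma_{V^\tau}$. Since $\tau$ is a pinned automorphism up to an inner one, $\sigma'$ is irreducible, or has an oper structure, whenever $\sigma$ does.

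\begin{prop}\label{algebras}
{\em (1)} If $\chi$ is an oper structure on $\sigma$, then $A_\sigma^+\simeq\V_\chi\otimes L$, and the currents of $A^+_\sigma$ correspond to the diagonal currents.

{\em (2)} There is a homomorphism of chiral algebras $\fD\to A_\sigma^+\otimes A^-_{\sigma'}$ which is the identity on both families of currents.
\end{prop}

\begin{proof}
(1) We claim that $(\V_\crit\otimes L)^{G[[t]]}=\z$. Grade by loop rotation. The characters of $\V_\crit$ and $\V_0^+$ agree, so by Proposition \ref{KL} the invariants have the same character as $L^G$. Let $r$ be the rank of $G$. The lattice construction of $L$ and Weyl's denominator formula give
\begin{align*}
\on{ch}L^G&=\prod_{n\geq1}(1-q^n)^{-r}\sum_{w\in W}(-1)^{\ell(w)}q^{|\rho-w\rho|^2/2}\\
&=\prod_{n\geq1}(1-q^n)^{-r}\prod_{\alpha>0}(1-q^{(\rho,\alpha)})
=\prod_{i=1}^r\prod_{n\geq d_i}(1-q^n)^{-1}.
\end{align*}
This is the character of $\z$, and the claim follows.

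Now take $\M_I=(\V_\crit\otimes L)_I$. The natural map from $\z_I$ to $\Hom^\bullet(\V^+_{0,I},\M_I)$ is an isomorphism, since it is one on each stratum. Adjunction and \eqref{BD} give $\Hom^\bullet(T_I^+(V),\M_I)={\mathcal V}^*$. By \eqref{ev},
$$
\V_\crit\otimes L=\bigoplus_VT^+(V)\otimes{\mathcal V}^*,
$$
with bracket given by $m^+_{V,V'}$ and the tensor product of sections of ${\mathcal V}^*$ and ${\mathcal V}'^*$. Specializing the universal oper to $\chi$ replaces ${\mathcal V}$ by $\sigma_V$.

(2) Take $\M_I=\fD_I$. By \eqref{cdo} and \eqref{ev}, $\fD=\bigoplus_VT^+(V^{*\tau})\otimes T^-(V)$, and its bracket is the chiral tensor product of the maps $m^+$ and $m^-$. Map the summand of index $V$ to
$$
\bigl(T^+(V^{*\tau})\otimes\sigma_{V^\tau}\bigr)\otimes\bigl(T^-(V)\otimes\sigma_{V^\tau}^*\bigr)
$$
by inserting the identity section of $\sigma_{V^\tau}\otimes\sigma^*_{V^\tau}$. This section is horizontal and natural in $V$, and the section for $V\otimes V'$ is the product of those for $V$ and $V'$. So the map preserves the brackets.
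\end{proof}

\begin{cor}\label{local}
Let $\chi$ be an oper structure on $\sigma$ over the punctured discs at $S$. Every $A_\sigma^+$-module has the form $\bigoplus_cM_c\otimes L_c$, where the $M_c$ are $\chi$-modules, and it is $(K,\psi)$-equivariant if and only if all the $M_c$ are. In particular, the existence of a non-zero $(K,\psi)$-equivariant $\chi$-module depends only on the connection underlying $\chi$.
\end{cor}

\begin{proof}
Every module over the vertex algebra $L$ is a direct sum of irreducible integrable modules \cite{DLM}, which gives the decomposition. The $L_c$ are $K$-integrable, so if $M_c$ is equivariant then so is $M_c\otimes L_c$. For the converse, choose a non-zero finite-dimensional $K$-stable subspace $E\subset L_c$ and embed $M_c$ in $(M_c\otimes E)\otimes E^*$.
\end{proof}

\section{Cuspidality}\label{cusp}

To compute cohomology on $\B$ we need to replace it by a quasi-compact open subset. This is the only place where irreducibility enters directly.

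\begin{prop}\label{cuspidal}
An eigensheaf $\F$ with irreducible eigenvalue $\sigma$ is the direct image of its restriction to the preimage of a quasi-compact open substack of $\Bun_G$.
\end{prop}

\begin{proof}
View $\F$ on $\B/K(m)$, $m\geq1$. Let $P=MN_P\supset B$ be a maximal parabolic subgroup. Consider the stack of $P$-bundles with a trivialization over $mS$ of the induced $G$-bundle. It has a map $p$ to $\B/K(m)$. It also has a map $q$ to the stack ${\mathcal Y}$ of $M$-bundles with a section over $mS$ of the associated bundle with fiber $N_P\backslash G$. We will show that $q_*p^!\F=0$.

This suffices. Indeed, suppose that the Harder--Narasimhan coweight of a bundle is large on the simple root attached to $P$. Its canonical reduction to $P$ has $H^1(X,{\mathfrak n}_P(-mS))=0$, so the corresponding fiber of $q$ is the classifying stack of a unipotent group. By base change the $!$-fiber of $\F$ at this bundle vanishes. This applies to the geometric points of all but finitely many Harder--Narasimhan strata.

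Fix a geometric point $y$ of ${\mathcal Y}$, and extend scalars to its field. Let $\lambda\neq0$ be a dominant cocharacter which is central in $M$, and $V$ the representation of $\cG$ of highest weight $\lambda$. The group $J$ of line bundles trivialized over $mS$ acts on ${\mathcal Y}$ through $\lambda$. Let ${\mathcal H}$ be the direct sum of the cohomology sheaves of the $!$-pull-back of $q_*p^!\F$ under the orbit map $J\to{\mathcal Y}$ of $y$. We must show that ${\mathcal H}=0$.

\smallskip

{\em Step 1.} Choose a Borel reduction of the $M$-bundle of $y$. Every $P$-bundle above the orbit then has an Iwahori structure at each $x\in U$. So the above construction extends to a functor $\CT_x$ from sheaves with Iwahori structure at $x$ to complexes on $J$.

Arkhipov and Bezrukavnikov \cite[\S3]{AB} construct a monoidal functor $\Phi$ from $\cG$-equivariant complexes on $\cG/\check P$ (pulled back to the Springer resolution) to the Iwahori--Hecke category. It takes $V'\otimes\OO$ to the central sheaf of $V'$, which acts on $\F$ as the Hecke functor. It takes the line bundle $\OO(1)$ with sections $V$ to the direct image $j_\lambda$ of the constant sheaf on the cell of $t^\lambda$. This cell is the $N_P(\OO_x)$-orbit of $t^\lambda$. It parametrizes the modifications of a $P$-bundle which lie over the modification of its $M$-bundle by $\lambda$, and both projections of this correspondence are fibrations in affine spaces. Hence, up to a shift, $\CT_x$ takes convolution with $j_\lambda$ to translation on $J$ by $\OO(\pm x)$. The sign depends on conventions and plays no role.

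The image under $\Phi$ of $V\otimes\OO\to\OO(1)$ is invariant under changes of the local coordinate, so we may let $x$ vary. Apply it to $\F$, move $\sigma_V$ to the other side, and translate. Iterating $n$ times, we obtain maps of $\D$-modules on $J\times U^n$,
$$
\kappa_n:\;a_n^*{\mathcal H}\longrightarrow{\mathcal H}\boxtimes(\sigma_V^*)^{\boxtimes n},
$$
where $a_n(\ell,x_1,\dots,x_n)=\ell(\mp(x_1+\dots+x_n))$. At $(x,\dots,x)$ this map comes from $V^{\otimes n}\otimes\OO\to\OO(n)$. So there it takes values in ${\mathcal H}\otimes V_n^*$, where $V_n^*\subset\on{Sym}^nV^*$ is the span of the $n$th powers of the vectors in the cone over $\cG/\check P$.

\smallskip

{\em Step 2.} We show that $\kappa_n$ vanishes at $(x,\dots,x)$ for large $n$. The differential Galois group $\cG_\sigma$ is reductive, since it lies in no proper parabolic subgroup. Decompose $\sigma_V^*$ into irreducible connections, and suppose that $\kappa_n$ has a non-zero component along $\varrho=\varrho_1\boxtimes\dots\boxtimes\varrho_n$. The source of $\kappa_n$ is generated by sections which are constant along the fibers of the Abel--Jacobi map $U^n\to J$, and the target has no torsion over $\OO_{U^n}$. So $\varrho$ has a non-zero rational section which is horizontal along these fibers.

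Take $n$ so large that the divisors $x_i=x_j$ dominate the relevant component of $J$. Let $E$ be the algebraic closure in $\C(U^n)$ of the function field of that component. Since $\varrho$ is irreducible, it is obtained by extension of scalars from the $E$-vector space of its relatively horizontal sections. The field $E$ embeds in the function field of the divisor $x_i=x_j$, so the transposition $(ij)$ acts trivially on $E$. Hence $(ij)$ lifts to $\varrho$, and the lift is the identity along $x_i=x_j$. It follows that $\varrho_i\simeq\varrho_j$. By Schur's lemma the lift is a multiple of the permutation of the factors, so this permutation is a scalar on $\varrho_i\otimes\varrho_i$. Thus the $\varrho_i$ are isomorphic and of rank one.

At $(x,\dots,x)$, therefore, $\kappa_n$ takes values in the tensor product of ${\mathcal H}$ with
$$
V_n^*\cap\bigoplus_\epsilon\on{Sym}^nV^*_\epsilon,
$$
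where the $V_\epsilon^*$ are the eigenspaces of $\cG_\sigma$. These eigenspaces meet the cone only at $0$, because $\cG_\sigma$ has no fixed point on $\cG/\check P$. The ideal of the cone and the ideal of their union therefore together contain all forms of large degree. So the intersection is zero for large $n$.

\smallskip

{\em Step 3.} For a perfect complex $\E$ on $\cG/\check P$, let $\widetilde\E$ be the equivariant complex obtained by pushing $\OO_{\cG}\boxtimes\E$ forward under the action map. Extend $\Phi$ by continuity, and put
$$
{\mathsf h}(\E)=\bigoplus_{n\in\Z}H^\bullet\CT_x\bigl(\Phi(\widetilde{\E(n)})\star\F\bigr).
$$
This is a homological functor with values in graded $\on{Sym}V$-modules. As $\widetilde{\OO(n)}=\OO(n)\otimes\OO(\cG)$, the module ${\mathsf h}(\OO)$ is a sum of translates of ${\mathcal H}\otimes\OO(\cG)$. The action of a product of $n$ elements of $V$ factors through the map induced by $V^{\otimes n}\otimes\OO\to\OO(n)$. By Step 2, $V$ acts nilpotently on ${\mathsf h}(\OO)$.

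If ${\mathsf h}(\E)$ is non-zero with nilpotent action of $V$, the same is true for the cone of $v:\E\to\E(1)$, for any $v\in V$. Taking successive cones over a basis of $V$ leads from $\OO$ to the Koszul complex, which is acyclic. Hence ${\mathsf h}(\OO)=0$, and ${\mathcal H}=0$.
\end{proof}

\section{The cohomology of an eigensheaf}\label{coh}

\begin{prop}\label{global}
Let $\F$ be a non-zero eigensheaf over $U$ with irreducible eigenvalue $\sigma$, and let $k=k_\pm$. The groups $W^q=H^q(\B,\F\otimes\Theta^k)$ are $A_\sigma^\pm$-modules, with the currents acting in the usual way, and they are not all zero.
\end{prop}

\begin{proof}
By Proposition \ref{cuspidal} we may compute on a quasi-compact open subset $\B^0\subset\B$. There cohomology has finite amplitude, and commutes with colimits and with base change. Write $W^\bullet=R\Gamma(\B,\F\otimes\Theta^k)$.

Let $\B_I\to X^I$ classify $G$-bundles trivialized on the formal completion of $X$ along $S\cup\{x_i\}_{i\in I}$. Let $\M_I$ be the quasi-coherent direct image to $X^I$ of the pull-back of $\F\otimes\Theta^k$. It is a complex of $\D$-modules on $X^I$, with an action of the Kac--Moody algebra attached to $S\cup\{x_i\}$. Its restriction to a divisor $x_i=x_j$ or $x_i=s$ is the analogous complex with one point fewer. Over $U^I$, the scheme $\B_I$ is a torsor over $\B\times U^I$ under the group of arcs at the $x_i$. Descent, adjunction and the Hecke property give
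\begin{equation}\label{hecke}
\Hom^\bullet(T_I^\pm(V),\M_I)=R\Gamma(\B,H_{V^*}(\F)\otimes\Theta^k)=\sigma_V^*\otimes W^\bullet .
\end{equation}

\smallskip

{\em The module structure.} Put $A=A^\pm_\sigma$. On each stratum we keep only the part fixed by the center of $G$ at the moving points. By \eqref{ev} and \eqref{hecke}, this part of $H^q(\M_1)|_U$ is $A\otimes W^q$. Define the action of $A$ on $W^q$ to be the residue of $\M_1$ along $S$.

Stratify $X^2$ by the divisors $x_1=s$, $x_2=s$ and $x_1=x_2$. On the open stratum we obtain $(A\boxtimes A)\otimes W^q$. Its residue along the diagonal is the bracket of $A$, by \eqref{ev} and \eqref{hecke}. Applying the argument for \eqref{hecke} at $x_2$ alone, with $x_1$ as a parameter, we obtain $H^q(\M_1)\boxtimes A$ on the set $\{x_2\in U,\ x_1\neq x_2\}$. So the residue along $x_1=s$ is the action of the first factor, and similarly for $x_2=s$. The square of the differential in the Cousin complex of $\M_2$ is zero. At $(s,s)$ this is the Jacobi identity for a chiral module, and at $(s,s')$ it says that the actions at $s$ and $s'$ commute.

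Pull-back along $\B_1\to\B\times X$ shows that the sections $1\otimes w$ extend across $S$, with value $w$. So the unit acts as the identity. Let $a\in\g$, and let $f$ be a meromorphic function near $s$. Apply the element $af(t)/(t-x)$ of the Kac--Moody algebra to $1\otimes w$. The result is regular at $x=s$. For $x\neq s$ it is the sum of $f(x)a_{-1}\otimes w$ and of the action of this element on $w$ at $s$. Taking the residue in $x$ shows that the current $a$, integrated against $f$, acts as $af\in\ghat$.

\smallskip

{\em Non-vanishing.} Suppose that $W^\bullet=0$. By \eqref{hecke} and Proposition \ref{KL},
\begin{equation}\label{taut}
R\Gamma\Bigl(\B^0,\F\otimes\Theta^k\otimes\bigotimes_iE_{\lambda_i,x_i}\Bigr)=0
\end{equation}
for all weights $\lambda_i$ in the root lattice and all distinct points $x_i$ of $U$ over any extension field. Here $E_{\lambda,x}$ is the vector bundle associated with $E_\lambda$ and the fiber at $x$ of the universal bundle. Decomposing tensor products, we see that the points need not be distinct.

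Fix a geometric point $\PP_0$ of $\B^0$, and extend scalars to its field. Let ${\mathcal W}$ be the flat quasi-coherent sheaf on $\B^0$ whose fiber at $\PP$ is
$$
\Gamma\bigl(U,\Hom(\ad\PP,\ad\PP_0)\otimes\Omega_X\bigr).
$$
The cohomology of $\F\otimes\Theta^k\otimes{\mathcal W}^{\otimes d}$ is that of a quasi-coherent complex on $U^d$. By \eqref{taut} the derived fibers of this complex vanish at all points of the scheme $U^d$, so the complex is zero. Hence the direct summand $\F\otimes\Theta^k\otimes\Lambda^d{\mathcal W}$ has no cohomology either.

The trivializations give an isomorphism $\iota:\ad\PP_0\to\ad\PP$ over the discs at $S$. Consider the map
$$
{\mathcal W}\to\OO,\qquad w\mapsto\sum_{s\in S}\on{Res}_s\on{tr}(w\iota),
$$
and its Koszul complex $\Lambda^\bullet{\mathcal W}$. By the above, $\E=\F\otimes\Theta^k\otimes\Lambda^\bullet{\mathcal W}$ has no global cohomology. Its cohomology sheaves are modules over the structure sheaf of the zero scheme $Z$ of this map.

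By Serre duality, $\PP$ lies in $Z$ exactly when $\iota$ extends to $U$. In that case $\PP$ and $\PP_0$ induce the same $\Gad$-bundle with trivializations. There are only finitely many such $\PP$, so $Z$ is discrete and therefore affine. It follows that $\E=0$. At $\PP_0$ the Koszul differential vanishes, so the derived fiber of $\F\otimes\Theta^k$ is a direct summand of that of $\E$. Thus all the geometric fibers of $\F$ vanish. Since $\F$ comes from a stack locally of finite type, $\F=0$, a contradiction.
\end{proof}

Theorem \ref{theta} follows from Proposition \ref{global} and Corollary \ref{local}. So does the implication (a)$\Rightarrow$(b) of Theorem \ref{main}. For $x\in S$ we restrict a non-zero $M_c^q$ to the Kac--Moody algebra at $x$. For $x\notin S$ we use the vacuum module attached to a regular oper, together with Corollary \ref{local}.

\section{Transfer of level structures}\label{transfer}

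We now show that a level structure which occurs in one module can be produced from any other. The tool is the theorem of Arkhipov and Gaitsgory (\cite[\S6]{AG}, \cite[\S21]{FG}): global sections give an equivalence between twisted $\D$-modules on $\Gad(\K)/H$ and chiral $\fD$-modules at $S$ which are $H$-integrable on the right. Here $H$ is an open pro-unipotent subgroup, and the two families of currents act by left and right translations.

\begin{lem}\label{swap}
Let $W$ be a small complex of modules over one of the algebras $A_\sigma^+$, $A_{\sigma'}^-$, which is not acyclic. Let $W'$ be a non-zero small module over the other one, which is $(K,-\psi)$-equivariant. Then $\Av^{K,\psi}(gW)\neq0$ for some $g\in\Gad(\K)$.
\end{lem}

\begin{proof}
By Proposition \ref{algebras}(2), $W\otimes W'$ is a complex of $\fD$-modules. So it is the complex of sections of a non-zero bounded complex $\N$ of twisted $\D$-modules on $\Gad(\K)/H$, for a small normal subgroup $H\subset K$. After applying inversion if necessary, we may assume that left translations act through $W$. Then $\N$ is $(K,-\psi)$-equivariant on the right.

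The lowest cohomology sheaf of $\N$ has a non-zero submodule with support of finite type. Hence the $!$-restriction of $\N$ to some smooth affine variety $Y$ is non-zero. This restriction is countably generated, so it is defined over a countable subfield $k_0\subset\C$. It has a non-zero derived fiber at some point of the model of $Y$ over $k_0$, and the residue field of that point embeds in $\C$ over $k_0$. Thus $\N$ has a non-zero $!$-fiber at a complex point. Twisting $W$ translates $\N$ on the left, so we may assume that this point is the identity.

Let $\overline K$ be the image of $K$ in $\Gad(\K)$, and $\N_1\neq0$ the complex of derived sections of $\N$ supported on $\overline K/H$. By right equivariance, the cohomology sheaves of $\N_1$ pull back to direct sums of copies of the character sheaf on $K/H$. So they are also $(K,\psi)$-equivariant on the left. Looking at the lowest one, we see that the left average of $\N_1$ is non-zero. Since $\overline K/H$ is stable under $K$, left averaging commutes with taking sections supported on it. So the left average of $\N$ is non-zero. Its complex of sections is $\Av^{K,\psi}(W)\otimes W'$.
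\end{proof}

\begin{prop}\label{move}
Let $\chi$ be an oper structure on $\sigma$. Suppose that $A^-_{\sigma'}$ has a non-zero small module, and that there is a non-zero $(K,\psi)$-equivariant $\chi$-module. Then for every small complex $C$ of $\chi$-modules which is not acyclic, there is $g\in\Gad(\K)$ such that $\Av^{K,\psi}(gC)\neq0$.
\end{prop}

\begin{proof}
Let $M$ be a non-zero cyclic equivariant $\chi$-module, and let $L$ now stand for the product over $S$ of the basic representations. By Proposition \ref{algebras}(1), $M\otimes L$ is a small $(K,\psi)$-equivariant $A_\sigma^+$-module. Apply Lemma \ref{swap} to it and to the given $A^-_{\sigma'}$-module, with $\psi$ replaced by $-\psi$. A non-zero cohomology group of the resulting average is a small $(K,-\psi)$-equivariant $A^-_{\sigma'}$-module $W'$.

Now apply the lemma to $W'$ and $C\otimes L$. We obtain $g$ with $\Av^{K,\psi}(gC\otimes gL)\neq0$. The module $gL$ is integrable, so \eqref{proj} completes the proof.
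\end{proof}

\section{The non-vanishing of localization}\label{loc}

Let $\chi$ be an oper on $U$ with underlying connection $\sigma$. Fix $n\geq3$ such that $\chi$ has singularities of order at most $n$. Let $Z_n$ be the ring of functions on opers on the punctured discs at $S$ with this bound, and $R$ the quotient corresponding to opers on $U$. Both are polynomial rings, and $R$ is finitely generated. Its associated graded ring consists of the functions on
$$
\on{Hitch}=\bigoplus_iH^0(X,\LL^{d_i}),\qquad\LL=\Omega_X(nS).
$$
The center acts on $\UU=\Ind_{\on{Lie}K(n)}^{\ghat_\crit}\C$ through $Z_n$, and $\UU$ is free over $Z_n$ \cite{EF,FG}. Put $\UU_\chi=\UU\otimes_{Z_n}\C_\chi$.

For $g\in\Gad(\K)$, the stack $\B/gK(n)g^{-1}$ is good in the sense of \cite{BD1}. Indeed, the stratum with Harder--Narasimhan coweight $\mu$ has codimension at least $\sum\max(0,\langle\alpha,\mu\rangle-1)$, summed over the positive roots. The automorphism groups there have dimension $h^0(\ad\PP(-nS))$, which is no larger. So $\Delta(g\UU)$ is the $\D$-module of critically twisted differential operators. By the theorem of Beilinson and Drinfeld, in the form with level structure given in \cite{Zhu}, the ring $Z_n$ acts on it through $R$, and
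$$
\F_g=\Delta(g\UU)\overset{L}\otimes_R\C_\chi
$$
is an eigensheaf over $U$ with eigenvalue $\sigma$. That theorem does not say that $\F_g$ is non-zero. Since $Z_n$ is a polynomial ring over $R$,
\begin{equation}\label{sum}
\Delta(g\UU_\chi)\simeq\F_g\otimes\on{Tor}_\bullet^{Z_n}(R,\C_\chi)
\end{equation}
is a direct sum of shifts of $\F_g$.

\begin{lem}\label{components}
Let $C$ be a small complex of critical level. Suppose that $H_\bullet(\Gamma(U,\ad\PP),C)\neq0$ for some $\Gad$-bundle $\PP$ trivialized on the discs at $S$, defined over some extension field. Then $\Delta(gC)\neq0$ for every $g\in\Gad(\K)$.
\end{lem}

\begin{proof}
Localize $C$ on the scheme of $\Gad$-bundles with trivializations. Formula \eqref{BD} holds also for $\Gad$, with $V$ a representation of the simply-connected dual group \cite{BD1}. So each Hecke functor at a point of $U$ takes the localization to a non-zero finite direct sum of copies of itself. These functors permute the connected components transitively, so the localization is non-zero on every component. Finally, $\Delta(gC)$ is its pull-back under a surjection of $\B$ onto one of the components.
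\end{proof}

We now choose a level structure at which localization can be computed. Let $f$ be the sum of the negative simple root vectors, and choose a coordinate $t$ at each $s\in S$. Put
$$
K^0=N(\OO_S)K(n),\qquad\fw=\on{Lie}K^0,\qquad
\psi^0(a)=\sum_{s\in S}\on{Res}_s(f,a)\frac{dt}{t^n}.
$$
After conjugation by $t^{-n\rho}$, this is the $n$th adolescent Whittaker datum of Raskin. He proves \cite{Ra2} (see also \cite{DR}) that the Drinfeld--Sokolov functor, suitably shifted, is exact and fully faithful on $(K^0,\psi^0)$-equivariant modules of critical level, with values in modules over the center. It commutes with direct sums and takes $\chi$-modules to vector spaces. Hence all $(K^0,\psi^0)$-equivariant $\chi$-modules are direct sums of copies of a single module $Q$.

\begin{prop}\label{whit}
For every $g\in\Gad(\K)$, both $\Delta(gQ)$ and $\F_g$ are non-zero.
\end{prop}

\begin{proof}
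Let $\g=\bigoplus\g_j$ be the principal grading. Let $\PP$ be the $\Gad$-bundle induced from $\LL$ by $\rho$, so that $\ad\PP=\bigoplus\g_j\otimes\LL^j$. Trivialize it at $S$ by means of $dt/t^n$, and put $\fo=\Gamma(U,\ad\PP)$. We have $H^1(\LL^j)=0$ for $j>0$ and $H^0(\LL^j(-nS))=0$ for $j\leq0$. Therefore
$$
\fa:=\fo\cap\fw=\bigoplus_{j>0}\g_j\otimes H^0(\LL^j),\qquad
{\mathfrak c}:=\g(\K)/(\fo+\fw)=\bigoplus_{j\leq0}\g_j\otimes H^1(\LL^j(-nS)).
$$
The character $\psi^0$ vanishes on $\fa$ by the residue theorem.

Let $\UU^0=\Ind_\fw^{\ghat_\crit}\psi^0$. We compute $H_\bullet(\fo,\UU^0)$ from the Chevalley complex $\Lambda^\bullet\fo\otimes\UU^0$. Give it the Kazhdan--Kostant filtration, in which $\g_j(\K)$ has degree $1-j$ in both factors.

This filtration is not bounded below, but its terms of very negative degree are acyclic. To see this, as in \cite{Ra2}, filter such a term by the Poincar\'e--Birkhoff--Witt degree. The homology of the associated graded complex is the part of $\Lambda^\bullet\fa\otimes\on{Sym}{\mathfrak c}$ of very negative Kazhdan--Kostant degree. This is zero, because $\fa$ is finite-dimensional and ${\mathfrak c}$ lies in positive degrees. So the spectral sequence converges.

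The associated graded complex for the Kazhdan--Kostant filtration is a Koszul complex for affine-linear equations. Its homology is $\Lambda^\bullet\fa\otimes\OO(Y)$, where
$$
Y=f+{\mathfrak c}^*=f+\bigoplus_{j\geq0}\g_j\otimes H^0(\LL^{j+1}).
$$
The next differential is the Chevalley differential for the adjoint action of $\fa$. By Kostant's theorem, $Y\simeq\exp(\fa)\times\on{Hitch}$. So what remains is $\OO(\on{Hitch})$, placed in homological degree $\dim\fa$. The symbols of the central elements act on it as the coordinates of the Hitchin space.

The module $\UU^0$ has a finite $Z_n$-linear resolution with terms $\UU\otimes\Lambda^i(\fw/\on{Lie}K(n))$. It follows that $Z_n$ acts on $H_\bullet(\fo,\UU^0)$ through $R$. Comparing the associated graded modules, we conclude that $H_\bullet(\fo,\UU^0)$ is isomorphic to $R$, in a single degree. Hence the complex
$$
\UU^0\overset{L}\otimes_{Z_n}\C_\chi
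$$
has non-zero $\fo$-homology. On the one hand, it is represented by a bounded complex of direct sums of copies of $\UU_\chi$. On the other hand, its cohomology groups are equivariant $\chi$-modules, hence direct sums of copies of $Q$. So both $\UU_\chi$ and $Q$ have non-zero $\fo$-homology. The proposition follows from Lemma \ref{components} and \eqref{sum}.
\end{proof}

Assume from now on that $\sigma$ is irreducible. Proposition \ref{whit}, applied to an oper structure on $\sigma'$, gives a non-zero coherent eigensheaf with eigenvalue $\sigma'$. By Proposition \ref{global}, one of its cohomology groups at level $k_-$ is a non-zero small $A^-_{\sigma'}$-module. Thus the first hypothesis of Proposition \ref{move} is satisfied.

\begin{proof}[Proof of Theorem \ref{nonvan}]
Since $Q\neq0$, Proposition \ref{move} gives $g$ such that $C'=\Av^{K^0,\psi^0}(gC)$ is non-zero. This is a bounded complex whose cohomology groups are direct sums of copies of $Q$. Let $a$ be its top cohomological degree, and $b$ that of the non-zero complex $\Delta(Q)$. Then $H^{a+b}\Delta(C')$ is a non-empty direct sum of copies of $H^b\Delta(Q)$. So
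$$
\Av^{K^0,\psi^0}\Delta(gC)=\Delta(C')\neq0.
$$
Hence $\Delta(gC)$ has a non-zero fiber, and Lemma \ref{components} shows that $\Delta(C)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It remains to prove that (b) implies (a). By \cite{Ar} there is a non-empty finite set $S$ outside of which the level structures are unramified and $\sigma$ has a regular oper structure $\chi$. Let $S$ be any such set. By Corollary \ref{local}, condition (b) holds for the restrictions of $\chi$ to the punctured discs. Taking a tensor product over $S$, we obtain a non-zero $(K,\psi)$-equivariant $\chi$-module.

The module $\UU_\chi$ is non-zero and small. By Proposition \ref{move} there is $g$ such that $C=\Av^{K,\psi}(g\UU_\chi)$ is non-zero. This is a small complex of $\chi$-modules, so Theorem \ref{nonvan} gives
$$
\Av^{K,\psi}\Delta(g\UU_\chi)=\Delta(C)\neq0.
$$
By \eqref{sum}, the sheaf $\Av^{K,\psi}(\F_g)$ is non-zero. It is bounded and $(K,\psi)$-equivariant. Since averaging at $S$ commutes with the Hecke functors over $U$, it is an eigensheaf over $U$ with eigenvalue $\sigma$.
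\end{proof}

\begin{thebibliography}{GLC2}

\bibitem[ACL]{ACL} T. Arakawa, T. Creutzig and A. Linshaw, {\em $W$-algebras as coset vertex algebras}, Invent. Math. {\bf 218} (2019).

\bibitem[Ar]{Ar} D. Arinkin, {\em Irreducible connections admit generic oper structures}, arXiv:1602.08989.

\bibitem[GLC2]{GLC2} D. Arinkin, D. Beraldo, J. Campbell, L. Chen, J. F{\ae}rgeman, D. Gaitsgory, K. Lin, S. Raskin and N. Rozenblyum, {\em Proof of the geometric Langlands conjecture II: Kac--Moody localization and the FLE}, arXiv:2405.03648.

\bibitem[AB]{AB} S. Arkhipov and R. Bezrukavnikov, {\em Perverse sheaves on affine flags and Langlands dual group}, Israel J. Math. {\bf 170} (2009).

\bibitem[AG]{AG} S. Arkhipov and D. Gaitsgory, {\em Differential operators on the loop group via chiral algebras}, Int. Math. Res. Not. (2002), no. 4.

\bibitem[BD1]{BD1} A. Beilinson and V. Drinfeld, {\em Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.

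\bibitem[BD2]{BD2} A. Beilinson and V. Drinfeld, {\em Chiral algebras}, AMS Colloquium Publications {\bf 51}, 2004.

\bibitem[BG]{BG} A. Braverman and D. Gaitsgory, {\em Deformations of local systems and Eisenstein series}, Geom. Funct. Anal. {\bf 17} (2008).

\bibitem[CK]{CK} T.-H. Chen and M. Kamgarpour, {\em Preservation of depth in the local geometric Langlands correspondence}, Trans. Amer. Math. Soc. {\bf 369} (2017).

\bibitem[CG]{CG} T. Creutzig and D. Gaiotto, {\em Vertex algebras for $S$-duality}, Comm. Math. Phys. {\bf 379} (2020).

\bibitem[DR]{DR} G. Dhillon and S. Raskin, {\em Localization for affine $W$-algebras}, arXiv:2010.11434.

\bibitem[DLM]{DLM} C. Dong, H. Li and G. Mason, {\em Regularity of rational vertex operator algebras}, Adv. Math. {\bf 132} (1997).

\bibitem[EF]{EF} D. Eisenbud and E. Frenkel, appendix to M. Musta\c t\u a, {\em Jet schemes of locally complete intersection canonical singularities}, Invent. Math. {\bf 145} (2001).

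\bibitem[Fa]{Fa} J. F{\ae}rgeman, {\em Motivic realization of rigid $G$-local systems on curves and tamely ramified geometric Langlands}, arXiv:2405.18268.

\bibitem[FF]{FF} B. Feigin and E. Frenkel, {\em Quantization of soliton systems and Langlands duality}, arXiv:0705.2486.

\bibitem[Fr]{Fr} E. Frenkel, {\em Langlands correspondence for loop groups}, Cambridge University Press, 2007.

\bibitem[FGo]{FGo} E. Frenkel and D. Gaiotto, {\em Quantum Langlands dualities of boundary conditions, $D$-modules, and conformal blocks}, arXiv:1805.00203.

\bibitem[FG]{FG} E. Frenkel and D. Gaitsgory, {\em Local geometric Langlands correspondence and affine Kac--Moody algebras}, Progr. Math. {\bf 253}, Birkh\"auser, 2006; arXiv:math/0508382.

\bibitem[FGr]{FGr} E. Frenkel and B. Gross, {\em A rigid irregular connection on the projective line}, Ann. of Math. {\bf 170} (2009).

\bibitem[Ga]{Ga} D. Gaitsgory, {\em Construction of central elements in the affine Hecke algebra via nearby cycles}, Invent. Math. {\bf 144} (2001).

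\bibitem[GR]{GR} D. Gaitsgory and S. Raskin, {\em Proof of the geometric Langlands conjecture I: construction of the functor}, arXiv:2405.03599.

\bibitem[GK]{GK} M. Gorelik and V. Kac, {\em On simplicity of vacuum modules}, Adv. Math. {\bf 211} (2007).

\bibitem[HNY]{HNY} J. Heinloth, B. C. Ng\^o and Z. Yun, {\em Kloosterman sheaves for reductive groups}, Ann. of Math. {\bf 177} (2013).

\bibitem[Ra1]{Ra1} S. Raskin, {\em A geometric proof of the Feigin--Frenkel theorem}, arXiv:1106.3112.

\bibitem[Ra2]{Ra2} S. Raskin, {\em $W$-algebras and Whittaker categories}, Selecta Math. {\bf 27} (2021); arXiv:1611.04937.

\bibitem[Yi]{Yi} L. Yi, {\em On the physically rigidity of Frenkel--Gross connection}, arXiv:2201.11850.

\bibitem[FZ]{FZ} E. Frenkel and X. Zhu, {\em Any flat bundle on a punctured disc has an oper structure}, Math. Res. Lett. {\bf 17} (2010).

\bibitem[Yun]{Yun} Z. Yun, {\em Rigidity in automorphic representations and local systems}, Current Developments in Mathematics 2013, International Press, 2014.

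\bibitem[Zhu]{Zhu} X. Zhu, {\em Frenkel--Gross' irregular connection and Heinloth--Ng\^o--Yun's are the same}, Selecta Math. {\bf 23} (2017); arXiv:1210.2680 and arXiv:1603.05796.

\end{thebibliography}

\end{document}
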